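\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate,fullpage}
\renewcommand\thesection{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Quest}[equation]{Question}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cL{\mathcal L}
\newcommand\cX{\mathcal X}
\newcommand\Ga{\Gamma}
\newcommand\ga{\gamma}
\newcommand\la{\lambda}
\newcommand\om{\omega}
\newcommand\vp{\varphi}
\newcommand\wt{\widetilde}
\newcommand\ol{\overline}
\newcommand\re{\operatorname{Re}}
\newcommand\Gr{\operatorname{Gr}}
\newcommand\Lie{\operatorname{Lie}}
\newcommand\step[1]{\medbreak\noindent\emph{#1.}}

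\begin{document}
\title{Shafarevich mappings without period mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\rho$ be a complex linear representation of the fundamental group of a normal quasi-projective variety, with infinite local monodromy at infinity. We prove that the covering defined by $\ker\rho$ is holomorphically convex whenever the Zariski closure of the image is semisimple. No Hodge structure, integrality, rigidity or condition on the kernel is assumed. For arbitrary Zariski closure we give a necessary and sufficient condition, which involves only subvarieties with abelian monodromy.
\end{abstract}
\maketitle

\section*{Outline}
\begin{enumerate}[I.]
\item \emph{Introduction and statements of results}
\item \emph{The semisimple case}
\item \emph{The general linear case}
\item \emph{Further directions}
\end{enumerate}

\section{Introduction and statements of results}

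Shafarevich asked whether the universal covering of a smooth projective variety is holomorphically convex, that is, proper over a Stein space. Counterexamples have recently been announced \cite{OA26}. The main positive results come from coverings attached to linear representations, and these are our subject.

Throughout, $X$ is a normal irreducible complex quasi-projective variety. We fix a representation $\rho:\pi_1(X)\to \mathrm{GL}_n(\C)$ with image $\Ga$ and Zariski closure $G$, and write $X_\rho\to X$ for the covering with group $\Ga$. The \emph{monodromy} of a morphism $f:Z\to X$ is the image $\Ga_Z$ of $f^*\rho$. For a subvariety we use its normalization.

\begin{Quest}\label{Q}
For which $\rho$ is $X_\rho$ holomorphically convex?
\end{Quest}

Some condition at infinity is needed, as one sees by removing a point from a surface. We call $\rho$ \emph{proper} if, whenever a morphism from a smooth curve to $X$ fails to extend across a puncture, the local monodromy at that puncture has infinite order.\footnote{This is the nonextendability of \cite{BBT24}. A curve with finite local monodromy determines, by a weighted blow-up, a boundary divisor across whose generic point $\rho$ extends in the orbifold sense. The converse is clear.} This is automatic for projective $X$. We call $\rho$ \emph{large} if every curve in $X$ has infinite monodromy. A second obstruction goes back to Cousin: an infinite cyclic covering of a simple abelian surface has no nonconstant holomorphic function.

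Holomorphic convexity is known
\begin{enumerate}[(a)]
\item for the universal covering of a smooth $X$, when a proper higher Albanese mapping or a proper pure or mixed period mapping detects $\pi_1(X)$, by Green, Griffiths and Katzarkov \cite{GGK22};
\item for the covering that trivializes \emph{all} members of a nonextendable absolute Hodge set of local systems, by Bakker, Brunebarbe and Tsimerman \cite{BBT24}, following \cite{Ey04} and \cite{EKPR12} in the projective case;
\item for $X_\rho$, when $X$ is a compact K\"ahler surface and $X_\rho$ does not have two ends, by Liu \cite{Li26}, following \cite{KR98}.
\end{enumerate}
The covering in (b) is in general much larger than $X_\rho$, because $\rho$ has to be deformed. Whether $X_\rho$ itself is holomorphically convex when $G$ is semisimple is recorded as an open question, already in the compact case, in \cite[Remarque 5.6]{CCE15}.

We answer that question, and Question \ref{Q} for every proper $\rho$. Informally,
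\[
\text{\emph{the only obstruction is Cousin's, and semisimple monodromy excludes it.}}
\]

We use the following theorem \cite[Theorem 1.3]{BBT24}, which also holds for normal algebraic spaces. There is a dominant morphism, the \emph{Shafarevich mapping},
\begin{equation}\label{sh}
s:X\to S
\end{equation}
to a normal algebraic space, which contracts a curve exactly when its monodromy is finite. It is proper exactly when $\rho$ is proper, and $S$ is quasi-projective when $G$ is reductive. If $\Ga$ is torsion-free, then $\rho$ is the pullback of a large and proper representation of $\pi_1(S)$ with the same image, which we again call $\rho$. A finite \'etale covering makes $\Ga$ torsion-free without changing $X_\rho$.

\begin{thma}
Assume that the identity component of $G$ is semisimple.
\begin{enumerate}[{\rm (i)}]
\item If a morphism from a normal irreducible variety to $X$ has virtually solvable monodromy, then its monodromy is finite.
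\item If $\rho$ is large and proper, then $X_\rho$ is Stein.
\item If $\rho$ is proper, then $X_\rho$ is holomorphically convex. For any $\rho$, it is a dense Zariski open subset of a holomorphically convex space.
\end{enumerate}
\end{thma}

A polarized integral variation of Hodge structure has semisimple monodromy, and its period mapping is proper exactly when $\rho$ is proper. So (iii) contains the holomorphic convexity in \cite[Theorem B]{GGK22}, with the Hodge structure, the lattice, the finiteness of the kernel and the smoothness of $X$ all removed.

For general $G$, call a proper morphism $f:Z\to X$ a \emph{test variety} if $Z$ is smooth, connected and quasi-projective, $\Ga_Z$ is abelian, and $s\circ f$ is generically finite onto its image. For any smooth $Z\to X$ let $\cL(Z)$ be the complex span of the logarithmic $1$-forms $\om$ on $Z$ such that $\re\int_\ga\om=0$ for all $\ga\in\ker f^*\rho$.

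\begin{thmb}
Let $\rho$ be proper, with arbitrary $G$. The following are equivalent:
\begin{enumerate}[{\rm (i)}]
\item $X_\rho$ is holomorphically convex;
\item $Z_{f^*\rho}$ is holomorphically convex for every test variety;
\item $\dim\cL(Z)\geq\dim Z$ for every test variety.
\end{enumerate}
\end{thmb}

Cousin's example has $\dim\cL(Z)=1$ and $\dim Z=2$. The nilpotent and mixed period mappings of \cite{GGK22} satisfy (iii), as we explain at the end of Section III.

The substantive parts of Theorem A are (i) and (ii). The main new ingredient is Lemma \ref{rigid}: a harmonic bundle that splits along one holomorphic disc, with disjoint Higgs spectra, splits near that disc. Exhausting $X_\rho$ by harmonic maps at all places of a number field is the method of \cite{KR98}, \cite{Ey04} and \cite{BBT24}. The foliation on which these maps degenerate was studied by Mok \cite{Mok92} and Zuo \cite{Zu96}. Step 5 below takes the place of Simpson's Lefschetz theorem \cite{Si93} in their circle of ideas. The gauge used for Theorem B is, in the projective case, that of \cite[\S3]{Si92}.

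\section{The semisimple case}

We first collect the analytic tools, and then prove the three parts of Theorem A in order.

\step{Function theory}
Complex spaces are reduced, and psh means plurisubharmonic. We use these standard facts. Coverings of Stein spaces are Stein. The source of a finite surjective map is Stein if and only if the target is. A closed Stein subspace has a Stein neighborhood \cite{Siu76}. A space with a continuous strictly psh exhaustion is Stein. If $\vp$ is continuous and psh on $M$, then $M$ is Stein if and only if all the sets $\{\vp<c\}$ are (\cite{Na62}, \cite{St56}). A continuous psh function on a resolution of a normal space descends to that space.

\begin{Lem}\label{stein}
A complex space $M$ with a continuous psh exhaustion $\vp$ is Stein if
\begin{enumerate}[{\rm (a)}]
\item $\vp$ is strictly psh outside a closed Stein subspace $H$, or
\item $M$ has a holomorphic map with Stein fibres to a Stein space.
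\end{enumerate}
\end{Lem}

\begin{proof}
It suffices to find a strictly psh function near $K=\{\vp\leq c\}$, since adding $1/(c-\vp)$ then shows that $\{\vp<c\}$ is Stein.

In case (a), take $\sigma$ smooth and strictly psh near $H$, and a cutoff $\chi$ supported there and equal to $1$ near $K\cap H$. Then $\vp+\epsilon\chi\sigma$ works for small $\epsilon$.

In case (b), we may assume that near $K$ the map $F$ takes values in $\C^m$. Take smooth strictly psh functions $\sigma_i$ near finitely many fibres, and a suitable partition of unity $\chi_i$ near $F(K)$. The Levi form of $\sum(\chi_i\circ F)\sigma_i$ on a vector $\xi$ is at least $\epsilon|\xi|^2-C|\xi||dF(\xi)|$. So it suffices to add a large multiple of $|F|^2$.
\end{proof}

\begin{Lem}\label{max}
Let $M$ be Stein, $H\subset M$ closed analytic, and $K\subset M$ compact with $K\not\subset H$. Then some point of $K\setminus H$ lies on no nonconstant holomorphic disc contained in $K$.
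\end{Lem}

\begin{proof}
Let $\sigma$ be strictly psh, and let $F$ be holomorphic and vanish on $H$ but not on all of $K$. Take a point where $\sigma+\log|F|$ is maximal on $K$.
\end{proof}

\step{Harmonic maps}
Let $Y=\ol Y\setminus D$, with $\ol Y$ smooth projective and $D$ a simple normal crossing divisor. We quote two existence theorems.

\smallskip\noindent(H1) \cite{Mo07}. A local system on $Y$ is semisimple if and only if it has a tame, purely imaginary harmonic metric $h$. This metric is real analytic, unique up to flat automorphisms, and compatible with pullback. Write the flat connection as $\nabla=\partial+\bar\partial+\theta+\theta^*$. Then
\[
\nabla_\la=\partial+\bar\partial+\la^{-1}\theta+\la\theta^*
\]
is flat for all $\la\in\C^*$. The Higgs bundle extends to a logarithmic one on $\ol Y$, so it is algebraic. After a generically finite base change, the eigenvalues of $\theta$ are logarithmic $1$-forms. We regard $h$ as an equivariant pluriharmonic map to a symmetric space. In a flat frame, $\theta=-\frac12h^{-1}\partial h$.

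\smallskip\noindent(H2) \cite{GS92}, \cite{BDDM22}, \cite{CDY25}. A Zariski dense representation of $\pi_1(Y)$ in a semisimple group over a $p$-adic field has an equivariant, locally Lipschitz, pluriharmonic map $u$ to the building. Outside a closed set of Hausdorff codimension at least two, $u$ maps locally into an apartment. After a generically finite base change there are logarithmic $1$-forms $\om_i$, the \emph{spectral forms}, such that at these regular points the $\re\om_i$ are the differentials of the roots composed with $u$. We normalize the metric so that $|du|^2=\sum(\re\om_i)^2$ there. By continuity, $|du|^2\leq\sum|\om_i|^2$ along every smooth path.

\smallskip
In both cases the target is CAT(0). So $d(u,o)^2$ is psh for every point $o$, and its Levi form dominates a positive multiple of $|\theta|^2$, respectively of $\sum|\om_i|^2$.

We also need Simpson's estimate (cf.\ \cite{Si90}). Suppose that $\theta=f\,d\zeta$ on the disc $|\zeta|<R$, and that the eigenvalues of $f$ satisfy $\sum|\mu_i|^2\leq M^2$. Then, in the Hilbert--Schmidt norm,
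\begin{equation}\label{est}
|f(0)|\leq M+C/R,
\end{equation}
with $C$ depending only on the rank. Indeed, where $|f|>M$ one has
\[
\Delta\log|f|^2\geq c\,|[f,f^*]|^2/|f|^2\geq c'(|f|^2-M^2)^2/|f|^2.
\]
Evaluating this at a maximum of $(1-|\zeta|^2/R^2)|f|$ gives \eqref{est}.

\step{Splittings of harmonic bundles}
Simple groups will be adjoint, and will act on their Lie algebras.

\begin{Lem}\label{indec}
Let the monodromy on $Y$ be Zariski dense and unbounded in a simple group $G$. Then, on a connected open subset of $Y$, every flat self-adjoint endomorphism is scalar.
\end{Lem}

\begin{proof}
On the universal covering such an endomorphism is a constant matrix, and by analyticity it is self-adjoint everywhere. These matrices form a real vector space on which $\Ga$ acts, preserving the positive definite form $\operatorname{tr}P^2$. If the space contains a nonscalar element, then $G$ acts nontrivially on its complexification by Schur's lemma, hence faithfully. Then $\Ga$ is bounded.
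\end{proof}

\begin{Lem}\label{rigid}
Let $V$ be a harmonic bundle on a complex manifold, and $c$ a holomorphic disc centred at $x$. Let $Q\neq0,1$ be a flat orthogonal projector of $c^*V$. Assume that $\theta(c'(0))$ has disjoint spectra on the image and the kernel of $Q(0)$. Then $Q$ extends to a flat orthogonal projector of $V$ near $x$.
\end{Lem}

\begin{proof}
The hypothesis forces $c'(0)\neq0$, so we can choose coordinates in which $c$ is the $z_1$-axis. Write $\theta=\sum\theta_jdz_j$. As $Q$ is flat and self-adjoint, it is flat for every $c^*\nabla_\la$. Let $P=P_\la$ be the $\nabla_\la$-flat endomorphism near $x$ with $P(x)=Q(0)$. It is a real analytic projector, it equals $Q$ along $c$, and
\[
\partial_jP=-\la^{-1}[\theta_j,P],\qquad \bar\partial_jP=-\la[\theta_j^*,P].
\]
Since the $\theta_j$ commute, we can eliminate $\la$:
\[
[\theta_1,\partial_jP]=[\theta_j,\partial_1P],\qquad
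[\theta_1^*,\bar\partial_jP]=[\theta_j^*,\bar\partial_1P].
\]
Differentiating $P^2=P$ shows that $A=\partial_jP$ satisfies $PAP=(1-P)A(1-P)=0$. By the hypothesis on spectra, the linear map
\[
A\longmapsto\big([\theta_1,A],\ PAP,\ (1-P)A(1-P)\big)
\]
is injective at $x$. So it has a left inverse depending analytically on $z,\bar z$ and $P$. The same holds with $\theta_1^*$ in place of $\theta_1$. In a real analytic frame we obtain, for $j\geq2$, equations
\[
\frac{\partial P}{\partial z_j}=F_j\Big(z,\bar z,P,\frac{\partial P}{\partial z_1}\Big),\qquad
\frac{\partial P}{\partial \bar z_j}=F_j'\Big(z,\bar z,P,\frac{\partial P}{\partial \bar z_1}\Big),
\]
with $F_j,F_j'$ analytic and independent of $\la$. By induction on the order in the variables transverse to $c$, they determine the Taylor series of $P$ from $Q$. Hence $P_\la$ is independent of $\la$. It therefore commutes with $\theta$ and $\theta^*$ and is parallel for the unitary connection $\partial+\bar\partial$. Being self-adjoint at $x$, it is self-adjoint near $x$.
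\end{proof}

\begin{proof}[Proof of Theorem A{\rm (i)}]
Let $f:Z\to X$ be the morphism. Finite coverings, resolutions and generically finite base changes alter monodromy groups only by finite index. So we may assume that $X$ and $Z$ are smooth and that $G$ is simple. By (H1), $f^*\rho$ is semisimple, so we may also assume that $\Ga_Z$ is abelian.

Consider all representations $\rho':\pi_1(X)\to G$ that are irreducible on $\Lie G$ and have abelian monodromy on $Z$. Let $\Xi$ be the set of characters of $\pi_1(Z)$ that occur in some $f^*\rho'$. It is a constructible subset of $\operatorname{Hom}(\pi_1(Z),\C^*)$.

We claim that every $\chi\in\Xi$ is unitary. This is clear if $\rho'$ is bounded. Otherwise $\rho'$ is Zariski dense, since the Lie algebra of its Zariski closure is a nonzero invariant subspace. Group the characters of $f^*\rho'$ according to their moduli $|\chi|$. By (H1) this is an orthogonal flat splitting. On each summand the Higgs field is a scalar $1$-form whose real part represents a fixed nonzero multiple of $\log|\chi|$. If there were two summands, Lemma \ref{rigid} would apply to a general disc in $Z$, contradicting Lemma \ref{indec}. So all the $|\chi|$ are equal. The determinant is trivial, and the claim follows.

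A constructible set of unitary characters is finite. Choose a prime $\ell$ and an isomorphism $\C\cong\ol\Q_\ell$ under which the finitely generated group $\Ga$ is $\ell$-adically bounded. Then $\rho$, and each character $\chi$ of $f^*\rho$, extends continuously to the \'etale fundamental group. Let $k$ be a finitely generated field of definition for $f$ and the base points. For $\sigma\in\operatorname{Gal}(\ol k/k)$, the representation $\rho\circ\sigma$ is one of the $\rho'$ above, so $\chi\circ\sigma\in\Xi$. Thus $\log\chi\in H^1(Z_{\ol k},\ol\Q_\ell)$ has a finite Galois orbit. This cohomology group has weights $1$ and $2$, so $\log\chi=0$ and $\chi$ has finite order.
\end{proof}

\step{Proof of Theorem A{\rm (ii)}}
We write $S$ for $X$ and argue by induction on $d=\dim S\geq1$. A tilde denotes the inverse image in $\wt S=S_\rho$, or the induced covering.

\step{Step 1: reduction to a simple group over a number field}
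After a finite \'etale covering, $G$ is connected. Call a Zariski dense homomorphism from $\Ga$ to the $\ol\Q$-points of a simple group a \emph{specialization}.

Every $\ga\in\Ga$ of infinite order has infinite order in some specialization. To see this, pass to a simple quotient of $G$ in which $\ga$ has infinite order, and specialize the finitely generated $\ol\Q$-algebra of matrix entries. Irreducibility on the Lie algebra is an open condition. If some $\operatorname{tr}\ga^m$ is nonconstant, we can give it arbitrarily large absolute value. Otherwise the eigenvalues of $\ga$ are constant, and having infinite order is an open condition. An infinite irreducible subgroup is Zariski dense, as we saw above.

Choose finitely many specializations $\rho_i$, with Shafarevich mappings $s_i:S\to S_i$, such that the closed set
\[
\{(x,x')\in S\times S: s_i(x)=s_i(x')\text{ for all }i\}
\]
is minimal. Since $\rho$ is large, no curve is contracted by all the $s_i$.

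On a normal crossing completion of a resolution of $S$, there are finitely many local fundamental groups $\Z^k$ at the boundary. In each, the elements of finite order under all the $\rho_i$ form a saturated subgroup. Enlarge the family until these subgroups are minimal. Then $\oplus\rho_i$ is proper, so $S\to\prod S_i$ is finite.

After a finite \'etale covering the $\rho_i$ have torsion-free images, and $\wt S$ covers a space that is finite over $\prod(S_i)_{\rho_i}$. As $\dim S_i\leq d$, it suffices to treat the $S_i$. So we assume that $G$ is simple and $\Ga\subset G(K)$ for a number field $K$.

\step{Step 2: an exhaustion}
We consider only the finitely many places $v$ of $K$ at which $\Ga$ is unbounded. Let $\cX_v$ be the symmetric space or building at $v$, and let $u_v$ be the pluriharmonic map given by (H1) or (H2) on a resolution of $S$. The group $\Ga$ acts properly on $\cX=\prod\cX_v$. Put $u=(u_v)$. Replacing $S$ by a finite branched covering, we may assume that it has a resolution $Y=\ol Y\setminus D$ on which all Higgs eigenvalues and spectral forms are single-valued.

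For each real relation $\sum r_kc_1(D_k)=0$ among the components of $D$, the $\partial\bar\partial$-lemma gives a real pluriharmonic function on $Y$ with singularities $\sum r_k\log|q_k|$, where $q_k$ is a local equation of $D_k$. Let $b_1,\dots,b_m$ correspond to a basis of the relations.

Let $\Theta=(\theta_w)$ be the list of Higgs fields at the archimedean places $w$. Let $\om=(\om_1,\dots,\om_r)$ be the list of all the spectral forms and all the $\partial b_j$. The function
\[
\vp=d(u,o)^2+\sum b_j^2
\]
is continuous and psh on $\wt Y$, so it descends to $\wt S$. For some $\epsilon>0$,
\begin{equation}\label{levi}
i\partial\bar\partial\vp\geq\epsilon\,(|\Theta|^2+|\om|^2).
\end{equation}

We record what happens at the boundary. Let $y_n\in\wt Y$ lie over a sequence tending to $p\in D$, and suppose that $u(y_n)$ is bounded. Let $q_1,\dots,q_k$ define $D$ at $p$. For integers $t_j\geq0$, not all zero, put $\xi=\sum t_jq_j\,\partial/\partial q_j$. The value of a logarithmic form on $\xi$ has a limit at $p$, which we call its residue.

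The circle action generated by $\xi$ gives a path from $y_n$ to a point $\ga_ny_n$. Here $\ga_n\in\Ga$ has infinite order, because $\rho$ is proper. Apply \eqref{est} to the orbits of $\exp(\zeta\xi)$, $|\zeta|<R$, which shrink to $p$. Uniformly along these paths we get
\begin{equation}\label{res}
\limsup_n|\theta_w(\xi)|^2\leq\sum_i|\mu_{w,i}|^2,
\end{equation}
where the $\mu_{w,i}$ are the residues of the eigenvalues of $\theta_w$. So the paths have bounded length in $\cX$. After passing to a subsequence, $u(y_n)$ converges to a point $x$, and $\ga_n=\ga$ is constant by properness of the action. Moreover,
\begin{equation}\label{fix}
\text{\emph{$\ga$ fixes $x_v$ at each place $v$ where all the residues vanish.}}
\end{equation}

\begin{Lem}
The function $\vp$ is an exhaustion of $\wt S$.
\end{Lem}

\begin{proof}
Suppose that $\vp(y_n)$ is bounded. If the images of the $y_n$ accumulate in $Y$, then the $y_n$ accumulate in $\wt Y$ by properness of the action. Otherwise we may assume that the images tend to $p\in D$.

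All coordinates of the vector $(-\log|q_j(y_n)|)_{j\leq k}$ tend to $+\infty$. As the $b_j$ are bounded, this vector stays at bounded distance from the rational subspace of $\R^k$ that is annihilated by all the relations. That subspace therefore contains an integer vector $t$ with positive coordinates. The residues of a logarithmic form along the $D_k$ form a complex relation, so every residue on the corresponding $\xi$ vanishes. By \eqref{fix}, an element of infinite order fixes a point of $\cX$. This contradicts properness of the action.
\end{proof}

\step{Step 3: proper subvarieties}
We show that $\wt Z$ is Stein for every closed subvariety $Z\subsetneq S$, by induction on $\dim Z$. We may replace $Z$ by a finite \'etale covering of the normalization of a component. By (H1), we can then assume that the Zariski closure of $\Ga_Z$ is connected and reductive, and that the representation $\rho'$ to its adjoint group has torsion-free image.

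A curve with finite $\rho'$-monodromy has virtually abelian $\rho$-monodromy. By part (i) there is no such curve, so the Shafarevich mapping $Z\to S'$ of $\rho'$ is quasi-finite. Since $\dim S'<d$, the covering $S'_{\rho'}$ is Stein. Add to $\vp$ the pullback of a positive strictly psh function on it. The sum is a psh exhaustion of $\wt Z$, and is strictly psh over a dense Zariski open subset of $Z$. Lemma \ref{stein}(a) completes the induction.

If $(\Theta,\om)$ is injective on the general tangent space of $S$, then \eqref{levi} and Lemma \ref{stein}(a) show that $\wt S$ is Stein. We assume from now on that it is not injective, and derive a contradiction.

\step{Step 4: null curves}
Near each $p\in\wt S$ there is a holomorphic map $\Pi=(\pi,\varpi)$ to some $\C^N$ such that, on $\wt Y$,
\[
\ker d\pi=\ker\Theta,\qquad d\varpi=\om.
\]
The map $\pi$ comes from the loop group period mapping (cf.\ \cite{Da15}), as follows.

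Let $F\subset\wt Y$ be the fibre over $p$. It is compact and connected, so $\vp$ is constant on it, and $\Theta$ and $\om$ vanish along it by \eqref{levi}. Thus $\om$ has a primitive $\varpi$ near $F$. Likewise, for each $w$, there are $\nabla_\la$-flat frames $\Psi(\la)$ near $F$, for $|\la|=1$, which equal the identity on $F$ in the $\nabla$-flat trivialization. Take the Birkhoff factorization $\Psi=\Psi_+\Psi_-$, with $\Psi_+$ holomorphic for $|\la|<1$ and $\Psi_-=1+\pi_w\la^{-1}+\cdots$. Comparing coefficients of $\la^{-1}$ gives
\[
d\pi_w=-\Psi_+(0)^{-1}\theta_w\Psi_+(0).
\]
So $\pi=(\pi_w)$ is holomorphic, and $\Pi$ descends to the normal space $\wt S$.

Call a germ of a curve \emph{null} if $\Pi$ is constant on it. The functions $u$, $b_j$ and $\vp$ are constant on null curves. We claim that
\begin{equation}\label{dense}
\text{\emph{no null curve lies over a proper subvariety of $S$.}}
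\end{equation}
Let $Z$ be the Zariski closure of the image of an irreducible null curve. Since $\Theta$ and $\om$ are algebraic, they have a common kernel at the general point of $Z$. By semicontinuity of fibre dimension, every point of $\wt Z$ lies on a null curve in $\wt Z$. If $Z\neq S$, Lemma \ref{max} applied to $\wt Z\cap\{\vp\leq c\}$ contradicts Step 3. This proves \eqref{dense}.

By our assumption, every point of $\wt S$ lies on a null curve. Cutting with hypersurfaces and using \eqref{dense}, we see that the fibres of $\Pi$ have pure dimension one. Let $\Sigma\subset S$ be the complement of the smooth locus on which $Y\to S$ is an isomorphism and $(\Theta,\om)$ has rank $d-1$. By \eqref{dense}, $\Pi$ has discrete fibres over any divisor, hence generic rank $d-1$ there. So $\dim\Sigma\leq d-2$, and $\wt\Sigma$ meets each fibre of $\Pi$ in a discrete set.

\begin{Lem}\label{chart}
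Each $p\in\wt S$ has arbitrarily small neighborhoods $U$ such that $B=\Pi(U)$ is a submanifold of dimension $d-1$, and $\Pi:U\to B$ has connected fibres and a holomorphic section avoiding $\wt\Sigma$.
\end{Lem}

\begin{proof}
Let $C$ be the fibre through $p$. Choose a holomorphic function $z$ that vanishes at $p$ and is nonconstant on each branch of $C$. After shrinking and rescaling, $(\Pi,z)$ is a finite map from a neighborhood of $p$ onto $B\times\{|z|<2\}$, where $B$ is irreducible at $\Pi(p)$ and has dimension $d-1$. We can arrange that $p$ is the only point over $(\Pi(p),0)$, and that $C\setminus\{p\}$ avoids $\wt\Sigma$ and is unramified under $z$.

At a point of $C\setminus\{p\}$ with $|z|<1$, the map $\Pi$ embeds a transversal to $C$ into $B$. By irreducibility it maps onto the germ of $B$. So, after shrinking, $B$ is a ball and $\Pi$ has the required section. We may also assume that $(\Pi,z)$ is unramified and avoids $\wt\Sigma$ along $|z|=1$.

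Put $U=\{|z|\leq1\}$. The map $\Pi:U\to B$ is proper and open. By Ehresmann's theorem it is a fibre bundle outside $\Pi(\wt\Sigma\cap U)$, which is an analytic set of dimension at most $d-2$. The total space of this bundle is connected, because the interior of $U$ is connected and normal. A bundle with connected total space and a section has connected fibres. The remaining fibres are limits of these, so they are connected too.
\end{proof}

We call these neighborhoods \emph{charts}. A \emph{leaf} is a class of the equivalence relation generated by their fibres. The functions $u$, $b_j$ and $\vp$ are constant on leaves. Two charts at a point induce a local biholomorphism between their bases, which preserves $\om$ and $\ker d\pi$.

Let $S^\circ\subset S\setminus\Sigma$ be a dense Zariski open set on which $\Theta$ and each $\theta_w$ have constant rank. There $\cG=\ker\Theta$ is a foliation of positive rank. The subspace $\om(\cG_y)\subset\C^r$ depends algebraically on $y\in S^\circ$. It is constant along null curves, since it can be read off on the base of a chart. By \eqref{dense} it is a fixed subspace $A\subset\C^r$.

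\step{Step 5: the spectral forms vanish on $\cG$}
Suppose not. Then there are a finite place $v$ and a vector $a\in A$ whose coordinates $a_{v,i}$ at $v$ satisfy
\[
\kappa^2=\sum_i(\re a_{v,i})^2>0.
\]
The constant vector $(0,a)$ is tangent to each base $B\subset\C^N$ at a dense set of points, hence everywhere. So translation by $(0,ta)$, for real $t$, is a local flow on $B$. These flows agree under changes of chart.

They define a flow on the set of leaves. Indeed, cover the compact set $\{\vp\leq c\}$ by the interiors of finitely many compact sets $U_i'$, each lying in the interior of a chart $U_i$. Cover each $U_i'\cap U_j'$ by the interiors of finitely many charts inside $U_i\cap U_j$. This gives an $\epsilon>0$ such that, for $|t|<\epsilon$, the leaf reached from a point of $\{\vp\leq c\}$ is defined and independent of the chart. It is then locally constant along a leaf, so it depends only on the initial leaf. Along the flow the archimedean $u_w$ are constant, while the other components of $u$ and the $b_j$ have bounded speed. So $\sqrt\vp$ grows at most linearly, and the flow exists for all time.

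Let $\ell_y(t)\in\cX_v$ be the value of $u_v$ on the leaf reached from $y$ at time $t$. Using the section in Lemma \ref{chart}, we see that the singular set of $u_v$ on $B$ has Hausdorff codimension at least two. So almost every flow line in $B$ misses it. On such a line, $u_v$ is locally an affine path of speed $\kappa$ in an apartment. By continuity every $\ell_y$ is a local geodesic of speed $\kappa$. As $\cX_v$ is CAT(0), it is a geodesic.

Near a given point, the time $t$ flow is a finite composition of translations and changes of chart, so it preserves $\om$. Hence, for any smooth path $c$ from $y$ to $y'$ in $\wt Y$,
\[
d\big(\ell_y(t),\ell_{y'}(t)\big)\leq\int_c|\om|\qquad\text{for all }t.
\]
Since $\ell_{\ga y}=\ga\ell_y$, the group $\Ga$ fixes the endpoint of $\ell_y$ at infinity. It therefore lies in a proper parabolic subgroup, contradicting Zariski density.

\step{Step 6: a compact leaf of $\cG$}
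By Step 5, $u$ is constant on the leaves of $\cG$. There is at least one archimedean place, since otherwise $u$ would be constant and $\Ga$ finite. We choose $y\in\wt S^\circ$ such that, for every archimedean $w$,
\begin{enumerate}[(1)]
\item $\theta_w(T_y)$ contains no nonzero normal endomorphism;
\item no nontrivial element of $\Ga$ fixes $u_w(y)$.
\end{enumerate}
This is possible by Baire's theorem, for the following reasons.

For (1), work in a ball on which the distinct eigenforms of $\theta_w$ stay distinct. The sums of the projectors onto the generalized eigenspaces are finitely many holomorphic projectors $P$ that commute with $\theta_w$. A nonzero normal $\theta_w(\xi)$ is traceless, so it makes some $P\neq0,1$ self-adjoint at $y$. If $P$ were self-adjoint on an open set it would be flat there, contrary to Lemma \ref{indec}.

For (2), an element fixing $u_w$ on an open set fixes its whole image, by analyticity. The pointwise stabilizer of the image is normal in $\Ga$. If nontrivial, it is Zariski dense, hence irreducible, and fixes only one metric of determinant one. Then $u_w$ is constant and $\Ga$ is bounded at $w$.

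Let $L\subset\wt S^\circ$ be the leaf of $\cG$ through $y$. In flat frames, both $h_w$ and the subspace $\theta_w(T_{y'})$ are constant for $y'\in L$. By continuity the same holds on the closure of $L$ in $\wt S^\circ$. The differential of $u_w$ is a multiple of $\theta_w+\theta_w^*$. So at these points (1) shows that $u_\infty=(u_w)$ is an immersion transverse to $\cG$. It follows that $L$ is a connected component of $u_\infty^{-1}(u_\infty(y))\cap\wt S^\circ$. In particular, $L$ is closed in $\wt S^\circ$ and semianalytic in $\wt Y$.

The leaf $L$ is relatively compact in $\wt Y$. Otherwise, as $u$ is constant on $L$, there are $y_n\in L$ whose images tend to a point of $D$. Take $\xi=q_1\partial/\partial q_1$ in Step 2. By \eqref{res}, a subsequence of the endomorphisms $\theta_w(\xi)$ at $y_n$ converges to some $f\in\theta_w(T_y)$ with eigenvalues $\mu_{w,i}$ and $|f|^2\leq\sum|\mu_{w,i}|^2$. This inequality forces $f$ to be normal, so $f=0$ by (1). Then \eqref{fix} contradicts (2).

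Being semianalytic, $L$ has locally finite volume in $\wt Y$. By Bishop's theorem its closure is complex analytic. Its image in $S$ is thus a complete subvariety of positive dimension with finite monodromy. This contradicts the largeness of $\rho$ and proves (ii).\qed

\begin{proof}[Proof of Theorem A{\rm (iii)}]
We may assume that $\Ga$ is torsion-free. By (ii), the covering $S_\rho$ of the target of \eqref{sh} is Stein. Embed $X$ as a dense open subset of a normal variety $X'$ that is proper over $S$, with $X'=X$ if $\rho$ is proper. Then $X'\times_SS_\rho$ is holomorphically convex, and contains $X_\rho$ as a dense Zariski open subset.
\end{proof}

\section{The general linear case}

For Theorem B we need a psh exhaustion that sees the unipotent radical, and an analysis of a smallest subvariety whose covering is not Stein. We begin with the abelian part.

Let $Y$ be smooth and quasi-projective, with a representation $\rho$ of image $\Ga$. Let $\alpha:Y\to A$ be the Albanese mapping to a semi-abelian variety. Let $\Lambda$ be the kernel of $H_1(A,\Z)\to H_1(\Ga,\R)$, and put $A_\rho=\Lie(A)/\Lambda$. The projection $A_\rho\to\Lie(A)/\R\Lambda$ is proper. It pulls back to a pluriharmonic map
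\[
\beta:Y_\rho\to\R^m,
\]
and the forms $\partial\beta_j$ span $\cL(Y)$.

\begin{proof}[Proof of {\rm (i)$\Rightarrow$(ii)$\Rightarrow$(iii)}]
The first implication holds because $Z_{f^*\rho}\to X_\rho$ is proper.

For the second, let $Z$ be a test variety. Its Albanese mapping is proper, because each local monodromy at infinity has infinite order in the abelian group $\Ga_Z$. So $\beta$ is proper. If $\dim\cL(Z)<\dim Z$, then every point lies on a germ of a curve on which $\beta$ is constant. Since $s\circ f$ is generically finite, the Remmert reduction of $Z_{f^*\rho}$ is a proper modification onto a Stein space. Apply Lemma \ref{max} to the images of $\{|\beta|\leq c\}$ and of the exceptional set. This gives a contradiction.
\end{proof}

\step{A gauge for non-semisimple local systems}
For a harmonic bundle write $\nabla'=\partial+\theta^*$ and $\nabla''=\bar\partial+\theta$.

By \cite[\S1.2]{BBT24}, every local system $V$ on $Y=\ol Y\setminus D$ underlies an admissible, tame, purely imaginary variation of mixed twistor structure. We use the following consequences of the definition (\cite{Si97}, \cite[Chapter 9]{Mo15}).

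\smallskip\noindent(T1) There is a smooth family $\cE$, parametrized by $Y$, of holomorphic bundles on the projective $\la$-line. It has a weight filtration $W_\bullet$ and flat connections $\nabla_\la$ preserving $W_\bullet$, and $V$ is the fibre at $\la=1$. The only poles are a simple pole of $\nabla_\la^{1,0}$ at $0$ and a simple pole of $\nabla_\la^{0,1}$ at $\infty$. Each $\Gr^W_k\cE$ is the twist by $\mathcal O(k)$ of the family in (H1) for a harmonic bundle $V_0^{(k)}$. Put $V_0=\oplus V_0^{(k)}$. Its local system is the semisimplification of $V$.

\smallskip\noindent(T2) Near a point of $D$ where $V_0$ has trivial local monodromy, $\cE$ has a holomorphic extension $\cE_0$ across $D$ for $\la\neq\infty$, and an antiholomorphic extension $\cE_\infty$ for $\la\neq0$. On these, $\la\nabla_\la^{1,0}$ and $\la^{-1}\nabla_\la^{0,1}$ respectively are logarithmic. Both are filtered by $W_\bullet$ and induce the smooth extension of $V_0$. The residues map $W_k$ to $W_{k-2}$, which is what the existence of the relative monodromy filtration means here.

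\begin{Lem}\label{gauge}
There is a smooth isomorphism $V_0\to V$, given in flat frames by a unipotent matrix $g$, such that $\eta=g^{-1}dg$ has the following properties.
\begin{enumerate}[{\rm (a)}]
\item $\nabla'\eta=0$, where $\nabla'$ is the operator of $\operatorname{End}V_0$.
\item Near a point as in {\rm (T2)}, $g=\exp(\sum z_jN_j)\,g_0$ with $g_0$ bounded. Here $z_j=(2\pi i)^{-1}\log q_j$, and the $N_j$ are the logarithms of the local monodromies.
\item If $V_0$ is trivial, the kernels of $\eta^{1,0}$ and $\ol{\eta^{0,1}}$ are algebraic subsheaves of $T_Y$.
\end{enumerate}
\end{Lem}

\begin{proof}
Modify $\cE$ at $\la=\infty$ by setting $\cE'=\sum_kW_k(-k\cdot\infty)$. The graded pieces of $\cE'$ are trivial on each projective line, so $\cE'$ is too. Its fibre at $\infty$ is $V_0$ and its fibre at $1$ is $V$. This gives the isomorphism.

An operator that is regular at $\infty$ and preserves $W_\bullet$ acts on $\cE'|_\infty$ through its graded operator. So, in the trivialization of $\cE'$,
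\[
\nabla_\la=\partial+\la\theta^*+(\bar\partial+\eta^{0,1})+\la^{-1}(\theta+\eta^{1,0}).
\]
Flatness for all $\la$ shows that $\nabla'$ anticommutes with $\nabla''+\eta$. This proves (a).

Suppose that $V_0$ is trivial. Then $\eta^{1,0}$ is the logarithmic Higgs field of $\cE_0|_{\la=0}$. The operator $\bar\partial+\eta^{0,1}$ is the value at $\infty$ of $\nabla^{0,1}_\la$ on $\cE'_\infty$, so $\eta^{0,1}$ is an antiholomorphic logarithmic form. This proves (c).

For (b), choose smooth frames $e_0$ of $\cE_0$ for $|\la|\leq1$ and $e_\infty$ of $\cE'_\infty$ for $|\la|\geq1$. We take them holomorphic in $\la$, adapted to $W_\bullet$, and lifting one smooth frame of $V_0$. For $|\la|=1$, the two extensions are the Deligne extension and its conjugate. Therefore
\[
e_0=e_\infty\exp\Big(\sum\ell_jM_j\Big)b,\qquad \ell_j=-\log|q_j|.
\]
Here $b$ is smooth and unipotent, and the $M_j$ are constant multiples of the monodromy logarithms written in the frame $e_\infty$. The $M_j$ are smooth, strictly triangular, and commute. On $q_j=0$, the matrix $M_j$ is a multiple of the residue of $\nabla_\la$. That residue has a simple pole at $\infty$ on $\cE_\infty$ and lowers weights by two. So on $\cE'_\infty$ it is holomorphic for $|\la|\geq1$ and vanishes at $\infty$.

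Order the coordinates so that $\ell_1\geq\ell_2\geq\cdots$. Setting $q_1=0$ in all the $M_j$ changes the exponential by a right factor $1+O(|q_1|\ell_1^{m})$, for some $m$. Now split off $\exp(\ell_1M_1)$ on the left, and repeat with $q_2$, and so on. We find that $\exp(\sum\ell_jM_j)b$ is a loop holomorphic for $|\la|\geq1$ and equal to $1$ at $\infty$, multiplied on the right by a unipotent loop that is bounded in the Wiener algebra.

Birkhoff factorization of unipotent loops involves finitely many products and Fourier projections. Hence $\exp(\sum\ell_jM_j)b=c_-c_+$ with $c_-(\infty)=1$ and $c_+$ bounded. The frame $e_0c_+^{-1}$ trivializes $\cE'$. Evaluating it at $\la=1$ gives (b).
\end{proof}

Write $g=1+g_1+g_2+\cdots$, where $g_k$ lowers the weight by $k$, and decompose $\eta$ in the same way. Norms are taken in the harmonic metric of $V_0$.

\begin{Lem}\label{psh}
On the covering that trivializes $V$ there is a psh function $\Phi_V\geq\max_k|g_k|$, depending only on the $|g_k|$, whose Levi form locally dominates a positive multiple of $|\eta|^2$.
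\end{Lem}

\begin{proof}
Restrict to a disc with coordinate $z$, and put $e_k=|\nabla'g_k|^2+|\nabla''g_k|^2$. By Lemma \ref{gauge}(a) and the equation $\nabla g=g\eta$,
\[
\nabla'\nabla''g_k=\sum_{0<j<k}\nabla'g_j\wedge\eta_{k-j}.
\]
Hence $|\nabla'\nabla''g_k|\leq P_k\sum_{j<k}e_j$, where $P_k$ is a polynomial in $|g_1|,\dots,|g_{k-1}|$. The harmonic bundle equations give
\[
\partial_z\partial_{\bar z}|g_k|^2\geq e_k-2|g_k||\nabla'\nabla''g_k|,\qquad
\big|\partial_z|g_k|^2\big|^2\leq2|g_k|^2e_k.
\]
So $\sigma_k=(1+|g_k|^2)^{1/2}$ satisfies
\[
\partial_z\partial_{\bar z}\sigma_k\geq\frac{e_k}{2\sigma_k^3}-P_k\sum_{j<k}e_j.
\]
Put $\Phi_0=1$ and $\Phi_k=(\sigma_k+C\Phi_{k-1}^m)^4$, with $C$ and $m$ large. By induction, $\Phi_k\geq\sigma_j$ for $j\leq k$, and $\partial_z\partial_{\bar z}\Phi_k\geq\sum_{j\leq k}e_j$. Take the last $\Phi_k$.
\end{proof}

\step{Proof of {\rm (iii)$\Rightarrow$(i)}}
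We may assume that $\Ga$ is torsion-free. It suffices to show that $S_\rho$ is Stein. Suppose not, and choose an irreducible subvariety $S'\subset S$ of least dimension whose inverse image in $S_\rho$ is not Stein. Choose a smooth quasi-projective $Y$, proper over $X$, that maps generically finitely onto $S'$.

From now on $\Ga$ and $G$ refer to the monodromy of $Y$. Let $U$ be the unipotent radical of $G$, and $G_0$ the adjoint group of $G/U$. After a finite \'etale covering, $G$ is connected, and the images of $\Ga$ in $G/U$ and $G_0$ are torsion-free.

Replace $S$ by the Stein factorization of $Y\to S'$. Then $Y\to S$ is a resolution, $\rho$ is large and proper on $S$, and $S_\rho$ is not Stein. The inverse image of every proper subvariety of $S$ is Stein. We will show that $\Ga$ is abelian and $\dim\cL(Y)<\dim Y$, which contradicts (iii).

Let $s_0:S\to S_0$ be the Shafarevich mapping of the representation $\rho_0$ in $G_0$. By Theorem A, $(S_0)_{\rho_0}$ has a strictly psh exhaustion $\vp_0\geq0$. Put $\vp=\vp_0\circ s_0+|\beta|^2$. This is a psh function on $S_\rho$.

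\begin{Prop}\label{exh}
Each component $\Omega$ of $\{\vp<c\}$ has a psh exhaustion
\[
\Phi=\vp+(c-\vp)^{-1}+\sum_\tau\Phi_{V^\tau},
\]
where $V$ is the local system of $\rho$ and $\tau$ runs over finitely many automorphisms of $\C$.
\end{Prop}

\begin{proof}
Let $N$ be the kernel of $\Ga\to G_0\times H_1(\Ga,\R)$. An element of $N$ is central in $G/U$ and has finite order in its abelianization. So it has finite order in $G/U$, and therefore $N\subset U$.

Choose $\ol Y$ so that $(s_0,\alpha)$ extends to a morphism to a completion of $S_0\times A$. Let $Y'\subset\ol Y$ be the inverse image of $S_0\times A$. The covering with group $\Ga/N$ extends to a covering $Y_1'\to Y'$. It is proper over $(S_0)_{\rho_0}\times A_\rho$, so $\vp$ is an exhaustion of $Y_1'$. The semisimplification of each $V^\tau$ extends to $Y'$ with its harmonic metric, and is trivial on $Y_1'$.

Regard $\Omega$ as an open subset of $Y_\rho$. Its image in $Y_1'$ has compact closure. Take a connected, relatively compact, subanalytic open neighborhood of that closure, and remove the boundary divisor. The result has finitely generated fundamental group, with image $N_0\subset N$. So $\Omega$ is covered by the $N_0$-translates of finitely many lifted sectors $0\leq\re z_j\leq1$ in punctured polydiscs. Their local monodromies lie in $N_0$, and Lemma \ref{gauge}(b) holds on them.

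Let $\mathfrak n$ be the $\Q$-span of $\log N_0$. It is a finite-dimensional Lie algebra of nilpotent matrices. The map $\mathfrak n\otimes\C\to\prod_\tau\mathfrak{gl}_n(\C)$ is injective when $\tau$ runs over all of $\operatorname{Aut}\C$, because its kernel is defined over $\Q$. So it is injective for finitely many $\tau$. Use these $\tau$, and put $g=(g^\tau)$. Then $\exp(\mathfrak n\otimes\C)$ is a closed subgroup of the product, and $N_0$ is discrete in $\exp(\mathfrak n\otimes\R)$.

Suppose that $\Phi(y_n)$ is bounded. Write $y_n=\ga_ny_n'$, with $\ga_n\in N_0$ and $y_n'$ in one of the sectors. The matrices $g(y_n)=\ga_ng(y_n')$ are bounded. By Lemma \ref{gauge}(b), so are
\[
\ga_n\exp\Big(\sum(\re z_j)N_j\Big)\exp\Big(i\sum(\operatorname{Im}z_j)N_j\Big).
\]
The map $(x,\nu)\mapsto x\exp(i\nu)$ from $\exp(\mathfrak n\otimes\R)\times(\mathfrak n\otimes\R)$ to $\exp(\mathfrak n\otimes\C)$ is a homeomorphism. So the $\ga_n$ range over a finite set, and $\sum(\operatorname{Im}z_j)N_j$ is bounded.

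Since $\rho$ is proper, no nontrivial combination of the $N_j$ with nonnegative rational coefficients vanishes. The $N_j$ are rational, so the same holds for real coefficients. Hence the $\operatorname{Im}z_j$ are bounded, and the $y_n$ accumulate in $\Omega$.
\end{proof}

Since $S_\rho$ is not Stein, some $\Omega$ is not Stein. Fix it. By Lemma \ref{stein}(b), there is no holomorphic map from $S_\rho$ to a Stein space whose fibres lie over proper subvarieties of $S$. In particular $s_0$ is constant, so $G$ is solvable.

Suppose that $G$ is not nilpotent. Then it maps onto the affine group of the line. This gives a character $\chi$ of $\Ga$, of infinite order, with $H^1(Y,\chi)\neq0$. For such a character, some power $\chi^m$ is pulled back under a dominant morphism from $Y$ to a smooth curve (\cite{Ar97}, \cite{ACM13}). So $Y_\rho$ maps to an infinite covering of that curve, which is Stein. The map descends to $S_\rho$, and this has just been excluded.

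Thus $G$ is the product of a torus and $U$. In Proposition \ref{exh} we may take for $V$ the projection of $\rho$ to $U$, as it agrees with $\rho$ on $N$. Then $V_0$ is trivial. Let $\cF\subset T_Y$ be the common kernel of $\cL(Y)$ and of all the $(\eta^\tau)^{1,0}$ and $\ol{(\eta^\tau)^{0,1}}$. It is algebraic by Lemma \ref{gauge}(c). It has positive generic rank, since otherwise $\Omega$ would be Stein by Lemmas \ref{psh} and \ref{stein}(a).

The function $\Phi$ is constant on discs tangent to $\cF$. It follows that
\begin{equation}\label{first}
\text{\emph{every rational function $f$ with $df(\cF)=0$ is constant.}}
\end{equation}
Otherwise, let $Z\subsetneq S$ be the closure of a general level set. Lemma \ref{max}, applied to the compact set $\wt Z\cap\{\Phi\leq c'\}$ in the Stein space $\wt Z$, gives a contradiction.

Let $\om_1,\dots,\om_k$ be a maximal family in $\cL(Y)$ that is linearly independent at a general point. Any $\om\in\cL(Y)$ equals $\sum f_i\om_i$ with $f_i$ rational. Logarithmic forms are closed, so $\sum df_i\wedge\om_i=0$, and each $df_i$ lies in the span of the $\om_j$. By \eqref{first} the $f_i$ are constant. So a basis of $\cL(Y)$ is independent at a general point. As it vanishes on $\cF$, we get $\dim\cL(Y)<\dim Y$.

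Finally, suppose that the torsion-free nilpotent group $\Ga$ is not abelian. Then some nonzero $\kappa\in\Lambda^2H^1(\Ga,\Q)$ has cup product zero in $H^2(\Ga,\Q)$, hence in $H^2(Y,\Q)$. Use Deligne's splitting
\[
H^1(Y,\C)=I^{1,0}\oplus I^{0,1}\oplus I^{1,1}.
\]
The logarithmic forms are $I^{1,0}\oplus I^{1,1}$, and $I^{1,1}$ is spanned by the forms with imaginary periods. So $\cL=\cL(Y)$ contains $I^{1,1}$ and is bigraded. Also $H^1(\Ga,\C)\subset\cL+\ol\cL$.

Each bigraded component of $\kappa$ has cup product zero. Those of type $(2,q)$ lie in $\Lambda^2\cL$. They vanish, because $\cL$ is pointwise independent and nonzero logarithmic forms are not exact. By conjugation, $\kappa\in I^{1,0}\otimes I^{0,1}$.

The image of contraction with $\kappa$ is therefore a nonzero rational Hodge substructure of $H^1(\ol Y,\Q)$, contained in $H^1(\Ga,\Q)$. It defines a nonconstant morphism from $Y$ to an abelian variety whose invariant $1$-forms pull back into $\cL$. This contradicts \eqref{first}, and proves Theorem B.\qed

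\step{Remark}
Let $Z$ be a test variety for which $H^1(\Ga_Z,\Q)$ is a mixed Hodge substructure of $H^1(Z,\Q)$. It defines a morphism from $Z$ to a semi-abelian variety whose invariant forms pull back injectively into $\cL(Z)$. The fibres have finite monodromy, so the morphism is generically finite, and (iii) holds. By \cite{HZ87} this applies to unipotent integral variations of mixed Hodge structure. An admissible integral variation with abelian monodromy becomes unipotent on a finite \'etale covering, and such a covering does not affect (ii). This is why no obstruction appears for the period mappings of \cite{GGK22}.

\section{Further directions}

Part (i) of Theorem A also has a consequence for hyperbolicity.

\begin{Cor}
A normal projective variety that carries a large representation with semisimple Zariski closure is Kobayashi hyperbolic.
\end{Cor}

\begin{proof}
By Yamanoi \cite{Ya10}, every complex linear representation of the fundamental group of a smooth projective variety with a Zariski dense entire curve has virtually abelian image. Apply this to a resolution of the Zariski closure of an entire curve. By Theorem A(i) its monodromy is finite, so the curve is constant. Brody's theorem concludes the proof.
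\end{proof}

We have not answered Question \ref{Q} when $\rho$ is not proper. That case includes the trivial representation, and hence the problem of deciding which quasi-projective varieties are holomorphically convex. For semisimple $G$, Theorem A(iii) gives a holomorphically convex partial compactification.

Lemma \ref{rigid} is local and does not use algebraicity, but the Galois argument and the mapping \eqref{sh} do.

\begin{Quest}
Do Theorems A and B hold for Zariski open subsets of compact K\"ahler manifolds?
\end{Quest}

\end{document}
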